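# The Kleene star of a finite set of words up to conjugacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The bi-infinite concatenations of words from a finite set $L$ form a subshift, called a *renewal system*, whose finite factors are the factors of $L^*$. We determine which subshifts are conjugate to renewal systems. The only obstruction comes from short periodic orbits: the subshift must be presented by a strongly connected automaton in which the different ways of reading a periodic word can be assigned different phases of that word. We also show that conjugacy to a renewal system is decidable, and that it is PSPACE-hard. The condition holds trivially for irreducible shifts of finite type, which is the case asked about by Adler. It also implies that every irreducible sofic shift is flow equivalent to a renewal system.

## 1. Introduction

For a finite set $L$ of words, the factors of words from $L^*$ are called *completable*. It was long expected that completable words behave more simply than the words readable in an arbitrary automaton. Mika and Szykuła [8] showed otherwise: the shortest incompletable word can be exponentially long in the maximum length of a word of $L$, and its existence is PSPACE-complete. When $L$ is a code, a quadratic bound does hold [1].

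Their proof simulates an automaton by a finite set of words while preserving one property, the existence of an unreadable word. We ask which automata can be simulated with no loss at all, that is, up to an invertible local recoding.

### 1.1. Renewal systems

For a finite non-empty set $L$ of non-empty words, the *renewal system* $X(L)$ consists of the bi-infinite sequences that factor into words of $L$. Two subshifts are *conjugate* if a sliding block code maps one bijectively onto the other.

A *presentation* of a subshift $X$ is a strongly connected edge-labelled graph whose bi-infinite paths have exactly the points of $X$ as labels. The subshifts with a presentation are the *irreducible sofic shifts*. They include the renewal systems, since $X(L)$ is presented by the *flower automaton*, which has one cycle for each word of $L$, all passing through a common centre.

**Problem 1.1.** Which irreducible sofic shifts are conjugate to renewal systems? Can this be decided from a presentation?

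Adler asked whether all irreducible shifts of finite type are; see [2, 3, 6]. Goldberger, Lind, and Smorodinsky [2] proved that entropy gives no obstruction. Williams [11] found a sofic shift that is not conjugate to a renewal system. Restivo [10] treated the problem of deciding whether a sofic shift is *equal* to a renewal system. Johansen [3] studied the weaker form of Adler's question in which conjugacy is replaced by flow equivalence. We know of no earlier criterion or algorithm for Problem 1.1.

### 1.2. Separated presentations

Let $G$ be a presentation with state set $V$. Its *period* $d$ is the greatest common divisor of its cycle lengths. The states fall into $d$ *cyclic classes*, which every path visits in turn. Fix one class $V_0$.

For a primitive word $w=w_0\cdots w_{p-1}$, let $G_w$ be the graph on $V\times\mathbb Z/p$ with an edge $(q,i)\to(q',i+1)$ for every edge $q\to q'$ labelled $w_i$. We call $i$ the *phase*. A *component* of $G_w$ is a strongly connected component containing an edge.

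**Definition 1.2.** A family of components of $G_w$ is *separated* if one can choose a vertex $(q,i)$ with $q\in V_0$ in each of them so that the phases are distinct. The presentation $G$ is *separated* if, for every primitive $w$, the family of all components of $G_w$ is separated.

The choice of $V_0$ does not matter, since all chosen vertices can be moved one step forward. For $d=1$, the definition says that $G_w$ has at most $|w|$ components.

**Example 1.3.** Let $E$ be a non-empty relation between two disjoint alphabets, and let $\#,a_1,\dots,a_p$ be new letters. Let $X_{E,p}$ be the closure of the set of bi-infinite concatenations of $\#$ and the words
$$b\,(a_1\cdots a_p)^n\,c,\qquad (b,c)\in E,\quad n\ge0 .$$
This shift has a separated presentation if and only if $E$ is a union of at most $p$ Cartesian products (Proposition 6.2).

### 1.3. Contribution

**Theorem 1.4.** *A subshift is conjugate to a renewal system if and only if it has a separated presentation.*

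**Theorem 1.5.** *Given a presentation of $X$, it is decidable whether $X$ is conjugate to a renewal system. The problem is PSPACE-hard.*

For shifts of finite type the condition always holds, so Theorem 1.4 includes a positive answer to Adler's question. The main difficulty lies in the strictly sofic case, where the state of the automaton cannot be recovered from nearby letters.

Section 3 introduces an auxiliary tool, *cut systems*. Section 4 proves necessity and converts a separated presentation into a normal form. Section 5 builds the renewal system. Section 6 contains the consequences, including the flow equivalence of every irreducible sofic shift to a renewal system, and the proof of Theorem 1.5.

The use of markers, and of an entropy gap to find room for an encoding, follows Krieger [5]. Recording a state in the length of a word also occurs in [8]. Our construction enlarges the alphabet, and the set $L$ it produces need not be a code.

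## 2. Preliminaries

Graphs are finite and directed, and may have parallel edges. The set of finite factors of $X$ is $\mathcal L(X)$. *Position* $i$ of a sequence $x$ is the gap between $x_{i-1}$ and $x_i$. For a set of states $I$ and a word $v$, we write $I\cdot v$ for the set of states reached from $I$ by paths labelled $v$.

We use the following standard facts; see [6] for the first four.

- **(F1)** An injective sliding block code is a conjugacy onto its image, which is a subshift.
- **(F2)** An irreducible sofic shift has a *synchronizing* word $s\in\mathcal L(X)$, meaning that $us,sv\in\mathcal L(X)$ implies $usv\in\mathcal L(X)$. Every word of $\mathcal L(X)$ containing $s$ is synchronizing too.
- **(F3)** A proper subshift of an irreducible sofic shift has strictly smaller entropy.
- **(F4)** (Krieger's marker lemma.) For every $m\geq1$, positions in the points of a subshift can be marked by a local rule so that marks are at least $m$ apart, and $x_{[i-m,i+m]}$ has a period smaller than $m$ whenever no mark is at distance less than $m$ from $i$.
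- **(F5)** (Fine and Wilf.) A word of length at least $p+p'$ with periods $p$ and $p'$ has period $\gcd(p,p')$.

Every component of $G_w$ contains a vertex of phase $0$, so there are at most $|V|$ components. Each contains vertices with state in $V_0$ at $|w|/d$ or more phases. A greedy choice therefore shows that

$$\text{the components of } G_w \text{ are separated whenever } |w|\ge d|V|. \tag{1}$$

From now on we keep one primitive word from each rotation class.

## 3. Cut systems

**Definition 3.1.** Let $Z$ be a shift-invariant set of bi-infinite sequences over a finite alphabet, not necessarily closed. A *cut system* assigns a set $C(y)$ of positions to every $y\in Z$ so that, for some $R$, the following hold.

- **(a)** Any $R$ consecutive positions include an element of $C(y)$.
- **(b)** Every *splice* $y^-w_1\cdots w_k\,y^+$, $k\geq 0$, belongs to $Z$. Here $y^-$ has the form $y_{(-\infty,i)}$, each $w_t$ has the form $y_{[i,j)}$ with $j-i\ge R$, and $y^+$ has the form $y_{[i,\infty)}$. The sequence $y\in Z$ and the positions $i,j\in C(y)$ may be different for each factor.

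**Lemma 3.2.** *A subshift with a cut system is a renewal system.*

*Proof.* Let $L$ consist of the words $y_{[i,j)}$ with $i,j\in C(y)$ and $R\le j-i\le2R$. By (a), every point factors over $L$. By (b), every word of $L^*$ occurs in the subshift, which is closed. ∎

The next lemma shows that certain words can be forbidden without destroying a cut system.

Let the alphabet be the edge set of a graph with a distinguished vertex $o$. Sequences need not be paths. A path is *$o$-free* if none of its interior vertices is $o$. A *loop* is a non-empty $o$-free path from $o$ to $o$. A *hub position* lies between an edge entering $o$ and an edge leaving $o$.

Let $D$ be a finite set of loops, and let $\langle$ and $\rangle$ be two further loops. Let $\Omega$ be a finite set of *code words* $\langle x\rangle$, whose *contents* $x$ lie in $D^+$. Assume that no content is a proper suffix of another.

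Fix $R$. The *left context* of a position is the word before it, going back to and including the last edge that leaves $o$, and truncated to its last $R$ letters. The *right context* is defined symmetrically, with the first edge that enters $o$. For each $\omega\in\Omega$, let $A_\omega$ be a set of left contexts and $B_\omega$ a set of right contexts. An occurrence of $\omega$ is *forbidden* if the left context of its start is in $A_\omega$ and the right context of its end is in $B_\omega$.

**Lemma 3.3.** *Suppose that $Z$ has a cut system such that $C(y)$ contains all hub positions of $y$, and no element of $C(y)$ immediately follows a non-empty proper prefix of a loop from $D\cup\{\langle,\rangle\}$. Then the set $Z'$ of sequences in $Z$ without forbidden occurrences has a cut system.*

*Proof.* Longer contexts determine shorter ones. We may therefore assume that $R$ exceeds the constant of the cut system and the lengths of all code words. Call a position $i$ *blocked* in each of the following cases.

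1. A code word ends at $i$; or the edge before $i$ does not enter $o$ and a code word ends in $[i-R,i]$.
2. A code word starts at $i$; or the edge after $i$ does not leave $o$ and a code word starts in $[i,i+R]$.
3. The position follows $\langle x$, where $\omega=\langle x\rangle\in\Omega$, and the left context before this $\langle$ is in $A_\omega$.
4. The position precedes $x\rangle$ with $x\in D^+$, where either $x$ is a proper suffix of a content, or $\omega=\langle x\rangle\in\Omega$ and the right context after this $\rangle$ is in $B_\omega$.

For $y\in Z'$, keep the unblocked elements of $C(y)$.

We first check (a). Every occurrence of a code word $\omega$ in $y$ contains an unblocked hub position. If its left context is not in $A_\omega$, take the position before $\rangle$. Otherwise its right context is not in $B_\omega$, and we take the position after $\langle$. So a position blocked by case 1 or 2 is within a bounded distance of an unblocked hub position.

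In case 4, move to the position before the indicated $\rangle$. It can be blocked only by case 3, and then it lies in a code word. In case 3, move to the position after the indicated $\langle$. It can be blocked only by case 4, which has just been handled. This proves (a).

Now take a splice at kept positions whose finite factors have length at least $3R$. It lies in $Z$. Suppose that it has a forbidden occurrence of $\omega$. Together with its contexts, the occurrence has length at most $3R$, and it cannot lie in a single factor. So exactly one splicing position $i$ is interior to it.

If $i$ is at or before the start of $\omega$, then the right-hand factor was taken at a position blocked by case 2. If $i$ is at or after the end of $\omega$, case 1 applies to the left-hand factor. Otherwise, by hypothesis, $i$ lies between two loops of $\omega$. If the second one is $\rangle$, case 3 applies on the left; if not, case 4 applies on the right. Each possibility is a contradiction, so (b) holds. ∎

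## 4. From periodic words to anchors

### 4.1. Necessity

**Lemma 4.1.** *A subshift conjugate to a renewal system has a separated presentation.*

*Proof.* Let $\theta\colon X(L)\to X$ be a conjugacy of radius $r\geq1$. Let the states of $G$ be the paths of length $2r$ in the flower automaton. Its edges are the paths of length $2r+1$, labelled by the local rule of $\theta$. Then $G$ presents $X$. The states whose midpoint is the centre lie in one cyclic class and meet every cycle. In each component of $G_w$, choose a vertex with such a state.

Suppose that two chosen vertices have the same phase. Cycles through them give two periodic paths in the flower automaton, both at the centre at time $0$. Their labels have the same image under $\theta$, so the labels are equal. Following either path until time $0$ and the other one afterwards preserves the label. Thus each of the two components is reachable from the other, and they coincide. ∎

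### 4.2. Anchored presentations

**Definition 4.2.** A presentation $G$ is *anchored* if its labelling is a graph homomorphism $\pi\colon G\to H$ and there is a set $S$ of states, called *anchors*, such that:

- $S$ lies in one cyclic class and meets every cycle;
- $\pi$ is injective on $S$;
- one anchor $o$, the *hub*, is the only state with its image.

We derive this normal form from a hypothesis slightly weaker than separation, which will be useful for the algorithm.

A *selection* in a presentation $G$ specifies a separated family of components of each $G_w$. For $|w|\ge d|V|$ we require that all components be selected, as (1) permits. A path of $G$ *stays in* a component if it is the projection of a path in that component. A selection is *sufficient* if, for some $c$, every word of $\mathcal L(X)$ labels a path with no subpath of length $c$ that stays in an unselected component. In a separated presentation we can select everything, and this selection is sufficient.

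**Lemma 4.3.** *If a presentation of $X$ has a sufficient selection, then $X$ is conjugate to a shift with an anchored presentation.*

*Proof.* Put $m=d|V|^2$ and apply (F4). Number the pairs of states from $0$ to $|V|^2-1$. At some positions of $x\in X$ we *guess* a state of $V_0$.

- Let $j$ be a mark. If the $t$-th pair of states is joined by a path labelled $x_{[j,j+m)}$, fix one such path, depending only on this word and on $t$. The path is in $V_0$ at exactly one position of $[j+td,j+(t+1)d)$. At that position, guess its state.
- Suppose that $i$ lies in no interval $[j,j+m)$ with $j$ a mark, and that $x_{[i-m,i+m)}$ has a period smaller than $m$. By (F5), this determines a primitive word $w$ with $|w|<m$ and a phase at $i$. If the chosen vertex of a selected component of $G_w$ has this phase, guess its state.

There is at most one guess at each position $i$, and it depends only on $x_{[i-r,i+r)}$ for some fixed $r$.

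We claim that every $x\in X$ labels a path that agrees with the guesses on a set of positions with uniformly bounded gaps. By compactness, $x$ labels a path that never stays for $c$ steps in an unselected component. Divide $\mathbb Z$ into intervals of a large fixed length. We modify the path in each interval, keeping its endpoints and label.

If the interval contains $[j,j+m]$ for a mark $j$, substitute the fixed path for the relevant pair of states. Otherwise, by (F4) and (F5), the label has a period smaller than $m$, apart from bounded margins. The path there comes from some $G_w$ with fewer than $m|V|$ vertices. Hence a long subpath stays in one component, which must be selected. In a strongly connected graph, any sufficiently long path can be replaced by one with the same endpoints and length that visits a prescribed vertex at distance at least $m$ from both ends. Do this with the chosen vertex of the component. In both cases the new path agrees with a guess, which proves the claim.

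Increase $r$ so that some synchronizing word $s$ of length $2r$ labels a path with midpoint in $V_0$. Let $H$ be the graph whose vertices and edges are the words of $\mathcal L(X)$ of lengths $2r$ and $2r+1$. We present the higher block copy of $X$, whose points are paths in $H$.

Let $S$ consist of the words of length $2r$ that label a path of $G$ agreeing with the guess at its midpoint. Fix a large $\ell_0$. Consider each path of $G$ of length $\ell+2r$, where $1\le\ell\le\ell_0$, that agrees with the guesses at positions $r$ and $r+\ell$. For each one, join the two corresponding elements of $S$ by a new path of length $\ell$, labelled by the corresponding edges of $H$.

A bi-infinite path in the new graph yields a path of $G$ by concatenating the middle parts. Conversely, by the claim, every point of the higher block copy is obtained. Without the bound $\ell_0$, any two elements of $S$ would be joined by paths of all large lengths divisible by $d$, and by no paths of other residues. So, for large $\ell_0$, the new graph is strongly connected, has period $d$, and has $S$ in one cyclic class. For large $\ell_0$, this class also contains a state over $s$. By construction, $S$ meets every cycle and maps injectively to $H$.

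Finally, merge all states over $s$ into one state $o$ and make it an anchor. Since $s$ is synchronizing, the presented shift is unchanged. The new period divides $d$, so the anchors still lie in one class. Every new cycle passes through $o$. ∎

## 5. From anchors to a finite set of words

Throughout this section, $X$ has an anchored presentation $\pi\colon G\to H$ with state set $V$, period $d$, and $S\subseteq V_0$. We identify the anchors with their images in $H$.

The visits to $o$ divide a point of $X$ into *blocks*, which are loops or infinite $o$-free paths. Since only one state lies over $o$, every bi-infinite concatenation of blocks belongs to $X$. If only finitely many loops occur in $X$, they generate $X$ as a renewal system. We therefore assume that infinitely many occur.

### 5.1. The mechanism

If we cut points of $X$ at anchors and glue the parts freely, we get sequences that jump from one anchor to another. We will build a conjugate copy of $X$ that contains such sequences. Words avoiding the hub have less entropy than $X$. So the letters around a jump can be encoded by a genuine path of the same length through the hub, and Lemma 3.3 lets us remove that path.

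The difficulty is that a word leading from the hub to a desired state may lead to other states as well. The conjugate copy then contains jumps at which we must not cut. Within a long stretch we can cut elsewhere. But repeated cutting and gluing creates unbounded successions of short stretches, and these need cuts too.

To provide them, we use certain lengths as *signals*. A stretch of such a length tells the decoder in which state to enter the next stretch, so that an anchor is reached exactly at its end.

We first construct a set $Z$ of sequences with jumps and give it a cut system. We then map $X$ bijectively onto a subset of $Z$ of the kind treated in Lemma 3.3.

### 5.2. Constants

**Lemma 5.1.** *There are $1\le\gamma<\gamma'$ and a finite set $D_0$ of loops of $X$ with the following properties. The number of $o$-free words of length $n$ in $\mathcal L(X)$ is $O(\gamma^n)$. For all large multiples $n$ of $d$, the set $D_0^*$ has at least $\gamma'^{\,n}$ words of length $n$.*

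*Proof.* Two distinct loops generate a free monoid, so the entropy $h$ of $X$ is positive. Applying (F3) to the points avoiding $o$ gives a suitable $\gamma<e^h$. Choose $\gamma<\gamma'<\gamma''<e^h$.

Every word of $\mathcal L(X)$ extends by boundedly many letters to a product of loops. Hence, for arbitrarily large $n_0$, there are more than $\gamma''^{\,n_0}$ such products of length $n_0$. Take $n_0$ so large that the lengths of the loops of length at most $n_0$ have greatest common divisor $d$, and let $D_0$ consist of these loops. Concatenating the products and padding by a word of bounded length gives the bound. ∎

Put $Q=V_0\setminus\{o\}$. This set is non-empty, since otherwise $o$ would meet every cycle and there would be finitely many loops. We use the following *types*, where $q\in Q$:

- the *neutral* type $0$, and the type $\bot$ of a missing neighbour;
- the *forward* types $\mathsf f_q$ and $\mathsf F_q$;
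- the *backward* types $\mathsf b_q$ and $\mathsf B_q$.

The types $\mathsf F_q$ and $\mathsf B_q$ are *signals*, and each has an *armed* and an *unarmed* version. An omitted subscript or version is arbitrary. A *tag* is an ordered pair of types.

The definitions in Sections 5.2–5.4 are symmetric. The *mirror image* of a statement exchanges left and right, $\mathsf f$ and $\mathsf b$, and $\mathsf F$ and $\mathsf B$.

Choose distinct loops of $X$ outside $D_0$, denoted $\langle$, $\rangle$, $\star$, $\flat$, and $[\tau]$ for every tag $\tau$. Take each $[\tau]$ of length at least $2d$, and write $[\tau]=\tau'\tau''$ with $|\tau'|=d$. Put $D=D_0\cup\{\star\}$.

Let $I\subseteq Q$ be non-empty and contained in $o\cdot e$ for some $o$-free word $e$. Fix one such *entry word* $e_I$, and put $\overline I=o\cdot e_I$. Then $I\subseteq\overline I\subseteq Q$, and $d$ divides $|e_I|$. Put $\overline\emptyset=\emptyset$. *Exit words* are defined by the mirror image.

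Let $k=|Q|+1$, $\Delta=|V|+1$, and $M=(k+1)^2\Delta$. Any $\Delta$ consecutive states of a path in $G$ include an anchor.

Let $N\ge8M$ be a multiple of $d$ that exceeds the lengths of all the words chosen so far. None of these choices depends on $N$, which will be taken sufficiently large in Section 5.5. Define
$$\Lambda_j=\{n:\ |n-j(2N+8M)|\le(j+1)M\},\qquad \Lambda=\{\infty\}\cup\bigcup_{j\ge1}\Lambda_j .$$
All elements of $\Lambda$ exceed $2N$. For large $j$, consecutive intervals $\Lambda_j$ overlap, so $\Lambda$ contains every integer from some $K_0$ on. Put $K=2K_0+\Delta$.

### 5.3. Runs

A *run* is a finite or infinite $o$-free path in $H$ whose endpoints, where they exist, are anchors, and whose length is in $(N,N+8M]$ or exceeds $2N$. In the first case it is a *piece*. In the second it is *neutral* and has type $0$.

We consider a run $z$ together with the types $\lambda$ and $\rho$ of its left and right neighbours. If $z$ starts at $o$ or is left-infinite, then $\lambda=\bot$, and symmetrically for $\rho$.

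**Entering a run.** Let $v$ be the first $N$ letters of $z$. Define a set of states $\operatorname{In}(\lambda,z)$ as follows.

- If $z$ starts at $o$, it is $o\cdot v$.
- If $\lambda=\mathsf F_q$, it is $\overline{\{q\}}$, provided that $v$ ends at $\pi(q)$ and is a product of at most two words of $\mathcal L(X)$. If this proviso fails, the set is empty.
- In all other cases it is $\overline{S\cdot v}$.

The required entry words exist. For $\{q\}$, take the label of a shortest path from $o$ to $q$. For $S\cdot v$, take the label of a shortest path from $o$ to the initial anchor of $v$, followed by $v$. The mirror image defines $\operatorname{Out}(z,\rho)$.

The run is *right-good* if $z$ without its first $N$ letters labels a path from $\operatorname{In}(\lambda,z)$ to an anchor. A left-infinite run is right-good if it labels a left-infinite path ending at an anchor. *Left-good* is the mirror image. Right-goodness does not depend on $\rho$, and it is the same for all $\lambda$ other than $\mathsf F$.

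A *lift* of a neutral run is a path from $\operatorname{In}(\lambda,z)$ to $\operatorname{Out}(z,\rho)$ labelled by $z$ without its first and last $N$ letters. At an infinite end, nothing is removed or required.

**Types of pieces.** Divide the lengths in $(N,N+4M]$ into consecutive intervals of $\Delta$ integers. Assign to these intervals, cyclically, the $k$ classes $\mathsf b$ and $\mathsf B_q$ $(q\in Q)$. Do the same in $(N+4M,N+8M]$, with intervals of $(k+1)\Delta$ integers and the classes $\mathsf f$ and $\mathsf F_q$.

A piece has the class of its length. For a piece of class $\mathsf f$, fix a state $q$ such that the piece is right-good when $\lambda=\mathsf F_q$. If there is none, fix any $q\in Q$. The type of the piece is $\mathsf f_q$. A piece of class $\mathsf F_q$ has that type, and it is armed exactly when $\lambda$ is $\mathsf f$ or $0$. The mirror image gives the types of backward pieces.

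**Opening and closing.** The pair $(z,\rho)$ is *opening* if $z$ is left-good and one of the following holds.

- **(O1)** $|z|\in\Lambda$.
- **(O2)** $z$ is of class $\mathsf f$, and $\rho$ is not $\mathsf f$.
- **(O3)** $z$ is of class $\mathsf F_q$, and $\rho=\mathsf f_q$.
- **(O4)** $z$ is of type $\mathsf b_q$, $\rho$ is an armed $\mathsf B_q$, and $z$ is right-good when $\lambda=\bot$.

The mirror image defines when $(\lambda,z)$ is *closing*, with cases (C1)–(C4).

**Allowed runs.** A neutral run is *allowed* if $z=z'z''$ for runs $z',z''$ such that $(\lambda,z')$ is closing and $(z'',\rho)$ is opening.

A forward piece is *allowed* if it is left-good, does not start at $o$, and either is opening or falls under one of two exceptions:

- **(E1)** it is of class $\mathsf f$, and $\lambda$ is $\mathsf F$ or $0$;
- **(E2)** it is of class $\mathsf F$, $\lambda$ is $\mathsf f$ or $0$, and $\rho$ is $\mathsf b$ or $0$.

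The mirror image applies to backward pieces, with exceptions (E1′) and (E2′). The length of every finite allowed run is divisible by $d$.

**Lemma 5.2.** *Every allowed neutral run has a lift. Every run with a lift and with length in $\Lambda$ is allowed. If a lift visits an anchor at distance at least $K_0$ from the ends of the run, then this position splits the run into a closing and an opening run.*

*Proof.* For an allowed run $z'z''$, the paths witnessing goodness meet at anchors with the same image in $H$. These anchors are equal, so the paths form a lift.

Conversely, a visit of a lift to an anchor splits the run into a right-good and a left-good part. This proves the last assertion, and the second one for infinite runs. For a finite run, it suffices to find $\Delta$ consecutive positions at which both parts have suitable lengths.

Write $|z|=j(2N+8M)+e$ with $|e|\le(j+1)M$. If $j\ge2$ and $e\ge0$, every left length $2N+8M+e'$ with $M\le e'\le2M$ lies in $\Lambda_1$ and leaves a right length in $\Lambda_{j-1}$. If $e<0$, use $-2M\le e'\le-M$. Then (C1) and (O1) apply.

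Let $j=1$. For the right part we want class $\mathsf F_q$ if $\rho=\mathsf f_q$, and class $\mathsf f$ otherwise. Choose a backward class for the left part symmetrically. At least $M$ consecutive positions give a backward left length and a forward right length. Among them, $(k+1)\Delta$ consecutive positions give the desired forward class. Among those, $\Delta$ consecutive positions also give the desired backward class. ∎

### 5.4. Strands

A *strand* is a non-empty finite or infinite sequence of runs, each allowed with respect to its neighbours. Consecutive runs meet in a *jump*: the first ends and the second starts at different anchors, neither of which is $o$. Each finite end of the strand is of one of three kinds:

- a *hub end* is at $o$, and the neighbour type is $\bot$;
- a *free end* is not at $o$, and the neighbour type is $\bot$;
- a *dangling end* is not at $o$, and it carries the type, other than $\bot$, of an imaginary neighbour.

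Every jump and every dangling end has a tag, formed by the types on its two sides. A single allowed run with no free or dangling end must be neutral, so by Lemma 5.2 it is a block of $X$. We count it as a block and not as a strand.

A *cut* of a strand is one of the following:

- a position splitting a neutral run into a closing and an opening run;
- a jump from a closing run to an opening run;
- a free left end whose run is opening, or a free right end whose run is closing.

We make one restriction. A position is not a cut if the closing or opening run in question is a piece that reaches a dangling end. Cuts inside a block of $X$ are defined by regarding the block as a run with $\lambda=\rho=\bot$.

**Lemma 5.3.** *Any $15$ consecutive runs of a strand contain a cut. Every strand without dangling ends has a cut.*

*Proof.* Consider consecutive runs, none with a dangling end, that have no cut inside or between them. All are pieces. If a backward piece is followed by a forward one, then no exception applies to either, and the jump is a cut. So all the forward pieces precede all the backward ones.

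Suppose that $z_1,\dots,z_7$ are consecutive forward pieces. By (O3) and (E2), a signal $\mathsf F_q$ that is followed by a forward piece is followed by $\mathsf f_q$. By (O2) and (E1), the pattern $\mathsf{fff}$ does not occur. Hence, for some $j\in\{2,3,4\}$, the types of $z_{j-1},z_j,z_{j+1}$ are $\mathsf f,\mathsf F_q,\mathsf f_q$, and the signal is armed. No exception applies to $z_{j+2}$, so that piece is opening.

We show that $z=z_{j+1}$ is closing. It is left-good, and its right neighbour is forward, so it is also left-good for $\rho=\bot$. In particular, its last $N$ letters label a path ending at an anchor, and $z$ is a product of two words of $\mathcal L(X)$. The number $|z|-N$ is positive, at most $N$, and divisible by $d$. Thus $z$ without its first $N$ letters labels a path from some $q'\in Q$ to an anchor.

It follows that $z$ is right-good after $\mathsf F_{q'}$. By the definition of its type, it is right-good after $\mathsf F_q$. So (C4) holds, and the jump after $z$ is a cut, a contradiction.

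By symmetry, our sequence has at most $12$ runs. Applying this to the middle $13$ of $15$ runs proves the first assertion.

A strand with no dangling end and no cut would consist of finitely many forward pieces followed by finitely many backward pieces. If its first piece is forward, then that piece does not start at $o$, and no exception applies to it. So the left end is a cut. Otherwise the last piece is backward, and the right end is a cut. ∎

After cutting and gluing, the run next to the cut may change from a piece into a neutral run, or conversely. The rules make this harmless.

**Lemma 5.4.** *Let $z,z_1,z_2,\dots$ be consecutive runs, with $z$ opening. Give the left neighbour of $z_1$ either the type $0$ or the type of $z$, in either version if $z$ is a signal. The types of $z_1,z_2,\dots$, and whether these runs are allowed, do not depend on this choice. In cases (O1) and (O2), neither does the set of closing prefixes of $z_1$.*

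*Proof.* In case (O1) there is no choice.

In case (O2), the choice is between $\mathsf f$ and $0$. The only rule that distinguishes these as left neighbours is (E1), and $z_1$ is not of class $\mathsf f$.

In case (O3), $z_1$ is of class $\mathsf f$, and (E1) holds for each choice. The remaining requirements do not involve the left neighbour.

In case (O4), $z_1$ is an armed $\mathsf B_q$. The condition on types in (C3) holds after $\mathsf b_q$, and (E2′) holds after $0$. Right-goodness is the same after both.

In every case the type of $z_1$ is unchanged, so the later runs are unaffected. ∎

**The set $Z$.** For every tag $\tau$, add to $H$ a loop $\tilde\tau'\tilde\tau''$ at $o$, which is a copy of $\tau'\tau''$ with new edges and new interior vertices. We write a strand as the concatenation of its runs. At a dangling end with tag $\tau$ we attach a *cap*, namely $\tilde\tau'$ on the left or $\tilde\tau''$ on the right.

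A strand is *admissible* if it has a cut or has no free end. An *item* is a block of $X$ or an admissible strand. Let $Z$ consist of the bi-infinite sequences that are concatenations of items in which no two free ends are adjacent.

The boundaries between items are exactly the positions that follow an edge entering $o$ or precede an edge leaving $o$. Inside a strand, runs and caps are separated by the positions where consecutive edges do not match. So a sequence of $Z$ determines its items, runs, and types.

**Proposition 5.5.** *The set $Z$ has a cut system satisfying the hypotheses of Lemma 3.3.*

*Proof.* In every run or block of $y\in Z$ of length at least $K$, fix a lift. Of the cuts inside it or at its ends, retain only the visits of this lift to anchors at distance at least $K_0$ from the ends. Let $C(y)$ consist of these, all other cuts not discarded in this way, and all hub positions.

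The gaps are bounded inside runs and blocks by Lemma 5.2, and inside strands by Lemma 5.3. A boundary between items is a hub position or a free end. In the latter case the strand is admissible, so it has a cut within $15$ runs of that end. Hence there is an element of $C(y)$ within a bounded distance. This proves (a).

*One gluing.* Let $i$ and $i'$ be cuts or hub positions of $y,y'\in Z$. We show that $y_{(-\infty,i)}\,y'_{[i',\infty)}\in Z$. The left part ends either at $o$ with a whole item, or at another anchor with a closing run $z'$. The right part starts either at $o$ with a whole item, or at another anchor with an opening run $z''$.

If both vertices are $o$, we are concatenating items. If they are the same anchor other than $o$, then $z'z''$ is a neutral run, and it is allowed by definition.

In the remaining cases we create a jump or a free end. A closing run is never of class $\mathsf F$. By symmetry, it suffices to show that $z''$ is allowed after every $\lambda$ other than $\mathsf F$.

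- In case (O1), left-goodness gives a lift because $S\cdot v\subseteq\overline{S\cdot v}$, and Lemma 5.2 applies.
- In cases (O2) and (O3), $z''$ is an opening forward piece.
- In case (O4), $z''$ is right-good, and (E1′) holds.

By Lemma 5.4 and its mirror image, all other runs keep their types and remain allowed. The restriction on cuts ensures that a run with a dangling end also keeps its type, so the caps remain correct. A newly formed strand has a cut at the gluing position and is therefore admissible.

*Repeated gluing.* Suppose in addition that $i',j\in C(y')$ and $j-i'\geq K$. We claim that $j$ is still a cut or hub position after the gluing. Only cuts in the item containing $z''$ need attention.

If $j$ lies inside $z''$ or at its end, then the original run or block has length at least $K$. So $i'$ and $j$ are interior positions on its fixed lift. Following this lift shows that the part of the new run before $j$ is right-good. Its length is in $\Lambda$, so it is closing. The part after $j$ is unchanged.

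If $j$ lies further to the right, Lemma 5.4 applies. In cases (O3) and (O4), both $z''$ and the next run are pieces. Since $K>4N$, the position $j$ then lies strictly beyond both of them.

This proves the claim, and (b) follows by induction.

Finally, a cut that does not follow an edge entering $o$ follows an $o$-free path of length greater than $N$. So it cannot follow a non-empty proper prefix of one of the chosen loops. ∎

### 5.5. The encoding

The *shadow* of an allowed neutral run is obtained as follows. If the run starts at an anchor other than $o$, replace its first $N$ letters by the entry word used to define $\operatorname{In}(\lambda,z)$. Do the mirror image at the right end. The existence of a lift says precisely that the shadow is a block of $X$. Call the run *long* if its shadow has length at least $K$. A long run itself has length at least $K$, so it has a cut.

**Units.** The *segments* of an admissible strand are its runs that are not long, together with the first and last $N$ letters of its long runs, taken only at finite ends other than $o$.

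If the left end is free, collect segments from the left into a group. Stop with the first segment that either belongs to a long run, or is a run after which the truncated strand has a cut. Here truncation creates a dangling end carrying the type of the next run; truncation after the last run changes nothing. By admissibility and Lemma 5.3, we stop after at most $15$ segments.

Do the mirror image at a free right end. If the two groups share a segment, unite them; they then cover the whole strand.

The groups and the remaining single segments are the *units*. If a free right end is followed in $y\in Z$ by the item $\langle$, then the last unit *absorbs* this loop, and we regard its right side as a hub end.

The *record* of a unit consists of its letters and of the kind of each of its two sides. A side is a specified tag, the interior of a long run, a hub end, or a free end. The record determines the types of the runs in the unit, and the entry or exit word of any segment of a long run that it contains.

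**Code words.** To a record $U$ we assign a code word $\omega_U\in\langle\,\star\, D_0^*\,\rangle$. The *encoding* of $U$ is $\alpha\,\omega_U\,\beta$, and it must have the same length as $U$. In the table, the left side of $U$ determines $\alpha$ and a condition on the block before $\omega_U$. The right side determines $\beta$ and a condition on the block after $\omega_U$.

| side | $\alpha$ | block before $\omega_U$ | $\beta$ | block after $\omega_U$ |
|---|---|---|---|---|
| tag $\tau$ | $\tau''$ | is $[\tau]$ | $\tau'$ | is $[\tau]$ |
| interior of a long run | its exit word | has length $\ge K$ and ends with $\alpha$ | its entry word | has length $\ge K$ and starts with $\beta$ |
| hub end | $\flat$ | is $\flat$ | empty | any |
| free end | empty | any | empty | is not $\langle$ |

There are enough code words. A finite right-good or left-good run is a product of at most three $o$-free words of $\mathcal L(X)$. So a segment is a product of at most six, and a unit has at most $30$ segments. The number of records of length $n$ is therefore at most $c\,n^{180}\gamma^n$, with $c$ independent of $N$.

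There are finitely many records. Each has length $n\ge N$, and the required code word has length $n-O(1)$, divisible by $d$. By Lemma 5.1, for large $N$ we can choose all the $\omega_U$ distinct. Because of the initial $\star$, no content is a proper suffix of another.

Define $\psi\colon Z\to X$ by replacing every unit with its encoding, and the caps $\tilde\tau',\tilde\tau''$ with $\tau',\tau''$. The result is a concatenation of blocks of $X$, so it does lie in $X$.

### 5.6. Correctness

An occurrence of $\omega_U$ in $x\in X$ is *active* if both conditions from the table hold. Define $\phi(x)$ by replacing $\alpha\,\omega_U\,\beta$ with the letters of $U$ at every active occurrence. If exactly one half of a loop $[\tau]$ has been replaced, replace the other half by its copy.

The replaced intervals are disjoint. Indeed, code words cannot overlap, because of their brackets. The blocks $\flat$ and $[\tau]$ and the blocks of length at least $K$ do not occur inside code words. An entry word and an exit word cannot overlap in a block of length at least $K$. Hence $\phi$ is a sliding block code.

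**Lemma 5.6.** *For $x\in X$, the sequence $\phi(x)$ belongs to $Z$, and its units are those inserted at the active occurrences. Consequently, $\psi(\phi(x))=x$.*

*Proof.* Link two consecutive active occurrences if their encodings use the same block, which is a loop $[\tau]$ or a block of length at least $K$. Consider a maximal linked family, together with the blocks it uses. We show that it becomes an admissible strand.

The tags of adjacent records agree. Each run contained in a record is therefore allowed, as it was in the strand from which the record came.

A used block of length at least $K$ is replaced by a run from which the shadow substitution recovers that block. This run has a lift and has length at least $K$. By Lemma 5.2 it is allowed, and it is long.

Thus we obtain a strand, with caps at the unmatched tags. If it has a free end, then the record at that end contains a cut or a segment of a long run. So the strand is admissible.

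The stopping rule for a group depends only on the record of that group. A record formed by uniting two groups is a whole strand. Hence dividing our strand into units returns exactly the inserted records.

At a free right end with no absorbed loop, the next block of $x$ is not $\langle$. The next item is therefore not the loop $\langle$. Nor is it a strand with a free left end, whose encoding would start with $\langle$. So $\phi(x)\in Z$, and no additional loop is absorbed. ∎

By (F1), $X$ is conjugate to the subshift $\phi(X)$.

**Lemma 5.7.** *For suitable sets of contexts $A_\omega$ and $B_\omega$, the subshift $\phi(X)$ is the set of sequences in $Z$ without forbidden occurrences.*

*Proof.* Let $y\in Z$. The code word of every unit of $y$ is active in $\psi(y)$. This is immediate from the table, except at a free right end. There the next item is not $\langle$ and has no free left end. So its image under $\psi$ starts with a block other than $\langle$, as required.

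If $\psi(y)$ has no other active occurrences, then $\phi(\psi(y))=y$. By Lemma 5.6, this condition is also necessary for $y\in\phi(X)$.

Any other occurrence of a code word in $\psi(y)$ consists of loops that are unabsorbed items of $y$. Such occurrences correspond exactly to the occurrences of code words in $y$ that do not immediately follow a free end. Whether an occurrence follows a free end can be read from its left context.

The two conditions for activity concern the last $K$ letters of the image of the preceding item, and the first $K$ letters of the image of the following item. Units have bounded length and are determined by bounded neighbourhoods within their items, apart from the absorption of $\langle$. For large $R$, each context contains either the whole adjacent item or a sufficiently long part of it.

Absorption does not affect the conditions. It does not change the first block of the image of a strand. If the preceding item is an absorbed $\langle$, the preceding block becomes $\rangle$, and no condition on the block before a code word distinguishes these two loops.

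So the left condition is determined by the left context and the right condition by the right context. Let $A_\omega$ consist of the left contexts that satisfy the left condition and do not end with a free end. Let $B_\omega$ consist of the right contexts that satisfy the right condition. ∎

Proposition 5.5 and Lemmas 5.7, 3.3, and 3.2 now give the following.

**Theorem 5.8.** *Every shift with an anchored presentation is conjugate to a renewal system.*

Together with Lemmas 4.1 and 4.3, this proves Theorem 1.4.

## 6. Consequences

### 6.1. Finite type and flow equivalence

Replacing every letter by a non-empty word of distinct letters of its own preserves the flow equivalence class of a subshift. So does conjugacy.

**Corollary 6.1.** *Every irreducible sofic shift is flow equivalent to a renewal system. If it is of finite type, it is conjugate to one.*

*Proof.* An irreducible shift of finite type is conjugate to the edge shift of a strongly connected graph. There each $G_w$ has at most one component, so Theorem 1.4 applies.

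Now let $X$ be any irreducible sofic shift. A single periodic orbit is a renewal system, so assume that $X$ has two periodic orbits. After a higher block recoding, some letter $a$ occurs in one of them but not in the other. A presentation with state set $V$ then has a closed path of length $n$ containing $k>0$ letters $a$, and one of length $n'$ containing none.

Replace $a$ by a word of length $t+1$ and every other letter by a word of length $t$, subdividing the edges accordingly. The new period $d'$ divides $nt+k$ and $n't$, so it divides $n'k$.

Over each primitive word there are still at most $|V|$ components. Each meets a fixed cyclic class at $t/d'$ or more phases. For $t\ge n'k|V|$, the new presentation is separated. ∎

### 6.2. Lower bounds

**Proposition 6.2.** *The shift $X_{E,p}$ of Example 1.3 is conjugate to a renewal system if and only if $E$ is a union of at most $p$ Cartesian products.*

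*Proof.* Put $w=a_1\cdots a_p$. Given such a union, take a base state with a loop labelled $\#$. For each non-empty product, add a cycle labelled $w$. Its initial state is entered from the base by the letters of the first factor, and returns to the base by the letters of the second.

This presentation has period $1$ and at most $p$ components over $w$. Over any other primitive word, all cycles pass through the base at a common phase, so there is at most one component. Hence the presentation is separated.

Conversely, take a separated presentation $G$. For a component of $G_w$, consider the letters $b$ that lead to a state $q$ such that $(q,0)$ reaches the component. Consider also the letters $c$ that leave a state $q$ such that $(q,0)$ is reachable from the component. The product of these two sets of letters is contained in $E$. For large $n$, every path labelled $bw^nc$ meets a component. So these at most $p$ products cover $E$. ∎

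Covering a relation by a given number of products is NP-complete [9], and $X_{E,p}$ has a deterministic presentation of polynomial size. The decision problem is therefore NP-hard already for deterministic presentations.

**Proposition 6.3.** *Conjugacy to a renewal system is PSPACE-hard.*

*Proof.* By [8], it is PSPACE-complete to decide whether every word over $\Sigma$ is completable for a given finite set $L\subseteq\Sigma^*$. Take new letters $a,b,c,e,\#$. Let $X$ be the closure of the bi-infinite concatenations of the words
$$b\,a^n\,e\,u\,\#\quad(u\text{ completable}),\qquad c\,a^n\,e\,u\,\#\quad(u\in\Sigma^*),\qquad n\ge0 .$$
The flower automaton of $L$ yields a presentation of $X$ of polynomial size.

If every word is completable, then $X$ is of finite type, and Corollary 6.1 applies. Otherwise, let $u$ be incompletable. In a separated presentation, $G_a$ has only one component. For large $n$, paths labelled $ba^n$ and $ca^neu\#$ both meet it. Joining them there gives a path labelled $ba^{n'}eu\#$, which is impossible. ∎

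### 6.3. Decidability

Theorem 1.4 does not bound the size of a separated presentation. We avoid the need for a bound by using two known tools.

The first is the *universal automaton* of $\mathcal L(X)$ [7]. Its states are the maximal pairs $(A,B)$ of non-empty languages with $AB\subseteq\mathcal L(X)$. It has an edge labelled $a$ from $(A,B)$ to $(A',B')$ when $Aa\subseteq A'$. It is finite and computable, and all its path labels lie in $\mathcal L(X)$. Every presentation of $X$ has a label-preserving homomorphism into it.

The second is Kirsten's theorem on *desert automata* [4]. Given an automaton in which some transitions are called *dry*, it is decidable whether there is a constant $c$ such that every accepted word has an accepting path without $c$ consecutive dry transitions.

**Lemma 6.4.** *An irreducible sofic shift $X$ is conjugate to a renewal system if and only if some subgraph of its universal automaton is a presentation of $X$ with a sufficient selection.*

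*Proof.* One direction is Lemma 4.3 together with Theorem 5.8.

For the other, let $G'$ be a separated presentation, and let $G$ be its image in the universal automaton. Then $G$ is a presentation of $X$, and each cyclic class of $G'$ maps into a cyclic class of $G$. Let $V$ and $d$ be the state set and period of $G$.

For $|w|<d|V|$, select those components of $G_w$ that contain the image of a component of $G'_w$. The images of the chosen vertices show that this family is separated.

Suppose that the image of a path of $G'$ stays in a component of $G_w$, and that the path has at least as many edges as $G'_w$ has vertices. The corresponding path of $G'_w$ contains a cycle, so the component is selected. Only finitely many $w$ have unselected components. The images of the paths of $G'$ therefore show that the selection is sufficient. ∎

*Proof of Theorem 1.5.* Hardness is Proposition 6.3.

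There are finitely many subgraphs and selections to consider in Lemma 6.4. Whether a strongly connected subgraph $G$ presents $X$ is an equality of regular languages. It remains to test whether a given selection is sufficient.

Put $\ell=2d|V|$. Build an automaton that follows a path of $G$ from any state, remembers its last $\ell-1$ edges, and accepts in every state. Call a transition dry if it completes a path of $\ell$ edges that stays in an unselected component.

A long stay in an unselected component gives many consecutive dry transitions. Conversely, the paths belonging to two consecutive dry transitions overlap in $\ell-1$ edges. By (F5), they have the same primitive word and matching phases, so they stay in the same component. Thus many consecutive dry transitions give a long stay in one unselected component.

Sufficiency is therefore exactly the property decided by Kirsten's theorem. ∎

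The exact complexity of the problem remains open.
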